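\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\tv}{\tilde{v}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
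\title[Transverse stability of solitary water waves]{Conditional nonlinear transverse stability of solitary gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that small line solitary waves of the three-dimensional gravity water wave equations are stable and asymptotically stable under perturbations of small energy, as long as the solution stays bounded in a fixed $C^k$ norm. The bound may be arbitrarily large, and no weighted norm of the perturbation is required to be finite. Previously only linear transverse stability was known, by work of Rousset and Sun (\cite{RS}).

The proof adapts the splitting by which Mizumachi and Tzvetkov (\cite{MT}) obtained $L^2$-stability of KdV solitons from linear stability in exponentially weighted spaces. We combine it with a conservation law for the energy carried along the crest.
\end{abstract}
\maketitle

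\section{Introduction}
We study irrotational gravity waves without surface tension over a flat bottom. Depth and gravity are normalized to $1$. The fluid occupies $\Omega(t)=\{-1<z<\eta(t,X)\}$, where $X=(x,y)\in\R^2$, and its velocity $u=\nabla\phi$ satisfies
\begin{equation}\label{eq:ww}
\begin{gathered}
\Delta\phi=0\ \text{ in $\Omega(t)$},\qquad \phi_z=0\ \text{ on $z=-1$},\\
\eta_t=u\cdot N,\qquad \phi_t+\tfrac12|u|^2+\eta=0\ \text{ on $z=\eta$},
\end{gathered}
\end{equation}
with $N=(-\nabla_X\eta,1)$. We write $p=-\phi_t-\frac12|u|^2$ for the dynamic pressure.

For $c>1$ close to $1$, \eqref{eq:ww} has a line solitary wave $(\eta_c(x-ct),\phi_c(x-ct,z))$ (\cite{FH,Be}). We normalize $\phi_c\to0$ as $x\to+\infty$ and extend $\phi_c$ smoothly above the surface by a fixed extension operator. Let $c_0=(1-\eps^2)^{-1/2}$ and $(\eta_0,\phi_0)=(\eta_{c_0},\phi_{c_0})$. For small $b=(s,m)$, put $c=c_0+m$, $\la s\ra=\sqrt{1+s^2}$, $\sigma(b)=c\la s\ra$ and
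\begin{gather*}
\eta^b(x)=\eta_c(x/\la s\ra),\qquad \phi^b(x,z)=\phi_c(x/\la s\ra,z),\\
u^b=(\phi^b_x,-s\phi^b_x,\phi^b_z),\qquad p^b=\sigma(b)\phi^b_x-\tfrac12|u^b|^2.
\end{gather*}
Evaluated at $x-sy-\sigma(b)t$, these functions describe a rotated solitary wave of speed $c$.

Since Kadomtsev and Petviashvili (\cite{KP}), these waves have been expected to be stable under perturbations which depend on $y$. The expectation has been confirmed for model equations. For the KP-II equation, the spectrum was studied in \cite{APS}, and nonlinear stability was proved by Mizumachi and Tzvetkov on the cylinder (\cite{MT0}) and by Mizumachi on the plane (\cite{M2,M3}). Mizumachi and Shimabukuro treated the Benney--Luke equation (\cite{MS}). See \cite{RS2} for the Euler--Poisson system.

Much less is known for the Euler equations. With strong surface tension, the energy-momentum method gives stability under two-dimensional perturbations, provided the solution stays bounded in a stronger norm (Mielke \cite{Mi}), but the waves are transversally unstable (\cite{RT}). Without surface tension the energy-momentum functional is infinitely indefinite. Pego and Sun (\cite{PS}) proved linear stability in two dimensions, in the exponentially weighted spaces of Pego and Weinstein (\cite{PW}). Rousset and Sun (\cite{RS}) proved linear transverse stability and left the nonlinear problem open. We solve that problem in the conditional sense of \cite{Mi}.

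The crest has to be allowed to bend. Given functions $\gamma(t,y)$ and $m(t,y)$, we set
\begin{equation}\label{eq:ansatz}
b=(s,m)=(\gamma_y,m),\quad r=x-c_0t-\gamma(t,y),\quad
(\bar\eta,\bar\phi,\bar u,\bar p)=(\eta^b,\phi^b,u^b,p^b)(r,z).
\end{equation}
We call a solution on $[0,T_*)$ \emph{regular} if $\inf_X\eta>-1$ at each time and $(\eta,\phi|_{z=\eta})$ differs from the solitary wave of speed $c_0$ by an element of $C^1([0,T_*);H^{12}(\R^2))$. This only serves to justify the computations, and the size of that element never enters.

\begin{thm}\label{thm:1}
There is an $\eps_0>0$ such that for every $\eps\in(0,\eps_0)$ and $R>0$ one can find $\delta_0>0$ and $C>0$ with the following property. Let $0<T_*\le\infty$, and let $(\eta,\phi)$ be a regular solution of \eqref{eq:ww} on $[0,T_*)$ with
\begin{gather}
\sup_{0\le t<T_*}\left(\|\eta(t)\|_{C^9(\R^2)}+\|u(t)\|_{C^9(\Omega(t))}\right)\le R,\label{eq:R}\\
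\delta:=\|\eta(0)-\eta_0\|_{L^2(\R^2)}+\|u(0)-\nabla\phi_0\|_{L^2(\Omega(0))}<\delta_0.\notag
\end{gather}
Then there exist $C^1$-functions $\gamma$ and $m$ such that
\begin{gather}
\sup_{0\le t<T_*}\left(\|\eta-\bar\eta\|_{L^2(\R^2)}+\|u-\bar u\|_{L^2(\Omega(t))}+\|(m,\gamma_y,\gamma_t)\|_{H^1(\R)}\right)\le C\delta,\label{eq:os}\\
\sup_{0\le t<T_*}\|\eta-\eta_0(x-c_0t-\gamma)\|_{L^\infty(\R^2)}\le C\delta^{2/3},\qquad
\int_0^{T_*}\|(m_y,\gamma_{yy})\|_{L^2}^2\,dt\le C\delta^2.\label{eq:os2}
\end{gather}
\end{thm}

If the solution is global, the wave leaves the radiation behind and regains its original amplitude, speed and direction.

\begin{thm}\label{thm:2}
Suppose $T_*=\infty$ in Theorem~\ref{thm:1}, and let $c_1=c_0-\eps^2/5$. Then as $t\to\infty$,
\begin{gather}
\|\eta-\bar\eta\|_{L^2(x\ge c_1t)}+\|u-\bar u\|_{L^2(\Omega(t)\cap\{x\ge c_1t\})}\to0,\label{eq:as}\\
\|(m,\gamma_y,\gamma_t)\|_{L^\infty(\R)}+\|\eta-\eta_0(x-c_0t-\gamma)\|_{L^\infty(x\ge c_1t)}\to0.\label{eq:as2}
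\end{gather}
\end{thm}

\begin{rem}
We do not prove global existence, and \eqref{eq:R} is a hypothesis. It does not require the solution to stay near any solitary wave. Theorem~\ref{thm:1} thus says that a small perturbation cannot destroy the wave unless the derivatives of the solution first become large. We have not tried to lower the index $9$.
\end{rem}

Our starting point is the argument of \cite{MT}, which goes back to \cite{M1,MPQ}. There the perturbation is written as $v_1+v_2$. A virial estimate shows that the non-localized part $v_1$ meets the soliton with finite total strength. The part $v_2$ lies in an exponentially weighted space and decays by linear stability. A conservation law bounds the sum. In \cite{MT}, $v_1$ is a small solution of the equation itself. No such global solution is available here, and we use instead the portion of the perturbation lying far ahead of the crest. The virial estimate is then a monotonicity formula in the spirit of \cite{MM}. For another use of virial inequalities in conditional stability, see \cite{BCM}.

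There are two further difficulties. The first is the loss of derivatives. We avoid it in the linear terms by using a relative energy (compare \cite{Da}), and in the nonlinear terms by interpolating on unit cells. The second is that the linearized operator has no spectral gap, because long ripples on the crest decay only diffusively. As in Whitham's ray theory (\cite{Wh}), the slope and the energy of the crest obey two conservation laws. We use linear stability to express their \emph{fluxes} in terms of their densities. This gives a viscous system on the line, which we estimate with a cubic correction of the $L^2$-norm, as Mizumachi did for KP-II in \cite{M3}.

We close with some notation. Let $H^s_a=\{f\mid e^{ax}f\in H^s\}$ and $L^2_a=H^0_a$. The norm of $L^2(\R_y)$ is $\|\cdot\|$, $D=-i\pd_y$, and $k$ is the variable dual to $y$. The horizontal part of a vector $w=(w_1,w_2,w_3)$ is $w_h$. Except in the appendix, the constants in $\lesssim$ and $O(\cdot)$ may depend on $\eps$ and $R$.

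\section{Linear stability of line solitary waves}\label{sec:linear}
We first recall the properties of the profile (\cite{Be}, \cite[Theorem~5.1]{PS}, \cite[Theorem~1.1]{RS}). The function $\eta_c$ is even. There is a constant $\hat\kappa\in(0,1/10]$ such that, with $\kappa=\hat\kappa\eps$,
\begin{equation}\label{eq:profile}
|\pd_x^j\eta_0|+|\nabla^{j+1}\phi_0|\le C_j\eps^{2+j}e^{-5\kappa|x|}
\end{equation}
in the fluid, where $C_j$ is independent of $\eps$. (The interior bounds follow from those on the surface by the maximum principle.) The profile is smooth in $c$, and the $c$-derivatives of $\eta_c$ and $\nabla\phi_c$ also decay like $e^{-5\kappa|x|}$. Let $V=\pd_x\phi_0|_{z=\eta_0}$. As $\eps\to0$, both $\eps^{-2}\eta_0(\cdot/\eps)$ and $\eps^{-2}V(\cdot/\eps)$ converge, with their derivatives, to $\Theta(x)=\sech^2(\sqrt3x/2)$. We fix the weight $a=\hat a\eps=\kappa/2$.

Let $\Omega_0=\{-1<z<\eta_0(x)\}$, let $\Sigma$ be its section by a plane $y=\text{const}$, and let $\pd_N=\pd_z-\eta_0'\pd_x$ on its surface. By Poincar\'e's inequality in $z$ and the Lax--Milgram theorem, the problem
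$$\Delta\Phi=f\ \text{ in }\Omega_0,\qquad \Phi|_{z=\eta_0}=\varphi,\qquad \Phi_z|_{z=-1}=0$$
has a unique solution in $H^1_a$. By elliptic regularity it satisfies
\begin{equation}\label{eq:ell}
\|\Phi\|_{H^1_a}\lesssim\|\varphi\|_{H^{1/2}_a}+\|f\|_{L^2_a},\qquad
\|\Phi\|_{H^2_a}\lesssim\|f\|_{L^2_a}\ \text{ if $\varphi=0$}.
\end{equation}
For $f=0$ put $G\varphi=\pd_N\Phi$. In the moving frame, the linearization of \eqref{eq:ww} is $\pd_tv=\mL v$, where
$$\mL(\zeta,\varphi)=\big((\fc\zeta)_x+G\varphi,\ \fc\varphi_x-\fa\zeta\big),\qquad
\fc=c_0-V,\quad \fa=1-\pd_zp^0|_{z=\eta_0}=1+O(\eps^3).$$
We consider $\mL$ on $X_a=L^2_a(\R^2)\times H^{1/2}_a(\R^2)$. The Fourier transform in $y$ gives operators $\mL(k)$ on $L^2_a(\R)\times H^{1/2}_a(\R)$. In them $G$ is replaced by $G_k\varphi=\pd_N\Phi$, where $\Phi=\Phi_k[\varphi]$ solves $\Delta_{x,z}\Phi=k^2\Phi$ in $\Sigma$ with the same boundary conditions. By \eqref{eq:ell} on $\Sigma$, the operators $\Phi_k$ and $\mL(k)-\mL(0)$ are bounded and analytic in $k^2$ for $|k|\le1/2$. Differentiating the family of solitary waves gives
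$$\mL(0)\xi^1=0,\quad \mL(0)\xi^2=-\xi^1,\qquad \xi^1=(\eta_0',V),\quad \xi^2=(\pd_c\eta_0,\pd_c\phi_0|_{z=\eta_0}).$$

\begin{prp}[Linear stability (\cite{PS,RS})]\label{prop:RS}
There is a $\hat k_0>0$ such that the following holds for small $\eps$, with $k_0=\eps^2\hat k_0$.
\begin{enumerate}
\item \textup{(\cite[Theorem~3.1]{PS})} The spectrum of $\mL(0)$ in $\Re\lambda\ge-\hat a\eps^3/6$ consists of the eigenvalue $0$, whose algebraic multiplicity is two.
\item \textup{(\cite[Theorem~1.2, Corollary~1.5]{RS})} For $|k|\le k_0$, $\mL(k)$ has eigenvalues $\lambda(k)$ and $\lambda(-k)=\overline{\lambda(k)}$ with $\lambda(0)=0$. These eigenvalues and their rank two spectral projection $\Pi(k)$ are smooth in $k$. The norm of $e^{t\mL}(I-\Pi(D)1_{|D|\le k_0})$ on $X_a$ decays exponentially.
\end{enumerate}
\end{prp}

\begin{prp}\label{prop:sign}
For small $\eps$ we have $\Re\lambda(k)<0$ if $0<|k|\le k_0$. Moreover, $\lambda(k)=i\lambda_1k-\lambda_2k^2+O(k^3)$ with $\lambda_1,\lambda_2>0$.
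\end{prp}
The expansion is due to \cite{RS}. Since we need the sign on the whole interval, we give a proof in Section~\ref{sec:app}.

Next we introduce coordinates on the range of $\Pi(k)$. If $\pd_c\eta_0$ vanished identically, the second component $\varphi$ of $\xi^2$ would satisfy $G_0\varphi=-\eta_0'$ and $\fc\varphi'=-V$. This would give $0\le\int\varphi G_0\varphi=-\int\eta_0V/\fc<0$. By parity, $\eta_0'$ and $\pd_c\eta_0$ are therefore linearly independent. We fix $\tau_1,\tau_2\in C_0^\infty(\R)$ with
$$\la\xi^i,\tau_j\ra=\delta_{ij},\qquad\text{where }\la(\zeta,\varphi),\tau\ra:=\int\zeta\tau\,dx.$$
Let $E(c)=\frac12\int\eta_c^2+\frac12\iint|\nabla\phi_c|^2$ be the energy per unit length, and let
\begin{equation}\label{eq:HK}
\begin{gathered}
\mH(\zeta,\varphi)=c_0\int(V\zeta-\eta_0'\varphi)\,dx=c_0\int V\zeta\,dx+\iint_\Sigma\nabla\phi_0\cdot\nabla\Phi,\\
\mK(\Phi)=c_0\iint_\Sigma\Phi\,\pd_x\phi_0.
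\end{gathered}
\end{equation}
The second formula for $\mH$ holds for every $\Phi\in H^1_a(\Sigma)$ with trace $\varphi$, because $\pd_N\phi_0=-c_0\eta_0'$. Since $c_0V=\eta_0+\frac12|\nabla\phi_0|^2$ on the surface, $\mH$ is the first variation of the energy. Hence $\mH(\xi^1)=0$ and $\mH(\xi^2)=E':=E'(c_0)$. For $v=(\zeta,\varphi)$, the identity $\mL(0)\xi^1=0$ and Green's formula give
\begin{equation}\label{eq:lincons}
\mH(\mL(k)v)=c_0\int(VG_k\varphi-\varphi G_0V)\,dx=k^2\mK(\Phi_k[\varphi]).
\end{equation}

\begin{crl}\label{cor:lin}
We have $E'\ne0$, and there are $k_1\in(0,k_0]$ and $\nu_0>0$ with the following properties. Let $P=1_{|D|\le k_1}$, $\bP=\Pi(D)P$ and $|k|\le k_1$.
\begin{enumerate}
\item $\|e^{t\mL}(I-\bP)\|_{B(X_a)}\lesssim e^{-\nu_0t}$ and $\Re\lambda(k)\le-\nu_0k^2$.
\item The range of $\Pi(k)$ has a real basis $g_1(k),g_2(k)$, analytic in $k^2$, in which the coordinates of $v$ are $-\la v,\tau_1\ra$ and $\mH(v)$. In particular $g_1(0)=-\xi^1$ and $g_2(0)=\xi^2/E'$.
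\item Write $\mL(k)g_j=\sum_i\alpha_{ij}g_i$. Then
$$A(k)=\begin{pmatrix}\alpha_{11}/(ik)&\alpha_{12}\\-\alpha_{21}/k^2&\alpha_{22}/(ik)\end{pmatrix}$$
is analytic. There is an invertible analytic matrix $S(k)=\overline{S(-k)}$ such that $ikSAS^{-1}=\operatorname{diag}(\lambda(k),\lambda(-k))$.
\end{enumerate}
\end{crl}
\begin{proof}
By \eqref{eq:lincons}, the nonzero functional $\mH$ vanishes on the range of $\mL(0)$. This range contains $\xi^1$ and $\ker\Pi(0)$, so $E'\neq0$. Part (1) follows from the two propositions, since $\Re\lambda$ has a negative maximum on $k_1\le|k|\le k_0$. Part (2) holds at $k=0$, and then for small $k$ by analytic perturbation theory. The $\alpha_{ij}$ are real and analytic in $k^2$, and $\alpha_{11}$, $\alpha_{21}$, $\alpha_{22}$ vanish at $0$. Thus $A$ is analytic and $A(-k)=\overline{A(k)}$. Since $ikA(k)$ is similar to $(\alpha_{ij})$ for $k\neq0$, the real matrix $A(0)$ has the distinct eigenvalues $\pm\lambda_1$. This gives (3).
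\end{proof}
We will use freely that $P$ maps $L^1$ and $L^2$ into every $H^j(\R)$, and that $\|(I-P)f\|\lesssim\|f_y\|$.

\section{Decomposition of solutions around line solitary waves}
From now on $(\eta,\phi)$ is as in Theorem~\ref{thm:1}. With the notation \eqref{eq:ansatz}, let
$$\zeta=\eta-\bar\eta,\quad w=u-\bar u,\quad q=p-\bar p,\qquad |v|^2=\zeta^2+\int_{-1}^\eta|w|^2\,dz.$$
We look for $\gamma(t),m(t)\in PL^2(\R)$ such that
\begin{equation}\label{eq:orth}
P\int\zeta\,\tau_j(r)\,dx=0\qquad(j=1,2).
\end{equation}
Let $L$ be a large integer, to be chosen in Section~\ref{sec:thms}, such that $\tau_1$ and $\tau_2$ are supported in $(-L,L)$. The quantities to be estimated are
\begin{gather*}
d_1(t)^2=\int e^{-2\kappa|r-L|}|v|^2\,dX,\qquad d_2(t)^2=\int_{r<L}e^{2ar}|v|^2\,dX,\qquad d=e^{aL}d_1+d_2+\|b_y\|,\\
\bM(T)=\sup_{0\le t\le T}\left(\|b\|+\big\||v|\big\|_{L^2(\R^2)}\right),\qquad \bD(T)=\|d\|_{L^2(0,T)}.
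\end{gather*}
Here $d_1$ measures the waves which arrive from ahead, and $d_2$ measures the response of the solitary wave. We also put $\rho=e^{-4\kappa|r|}$ and $W^2=\int e^{-2\kappa|r|}|v|^2\,dX$, so that $W\le d$.

Implicit constants and constants $C$ are independent of $L$ and $T$, whereas $C_L$ may depend on $L$. We write $o(1)$ for a quantity bounded by $C_L\bM^\theta$ with some $\theta>0$. The estimates of Sections~3--8 are asserted on an interval $[0,T]\subset[0,T_*)$ on which \eqref{eq:orth} holds and $\bM=\bM(T)$ is sufficiently small.

\begin{lmm}\label{lem:interp}
For $j\in\mathbb Z^2$, let $Q_j=\{(r,y)\in j+[0,1]^2\}$ and $E_j=\int_{Q_j}|v|^2$. Let $A_j$ be the sum of the $C^2$-norms of $\zeta$ on $Q_j$ and of $w$ on the fluid column over $Q_j$. Then $A_j\lesssim E_j^{1/3}$. In particular, $\zeta$ and $w$ are $o(1)$ in $C^2$.
\end{lmm}
\begin{proof}
By \eqref{eq:R} and $b=Pb$, the functions $\zeta$ and $w$ are bounded in $C^9$. On uniformly Lipschitz bounded domains of dimension at most three we have the Gagliardo--Nirenberg inequality $\|f\|_{C^2}\lesssim\|f\|_{L^2}^{2/3}\|f\|_{C^9}^{1/3}$. We apply it first to $\zeta$. This shows that the columns are uniformly Lipschitz, and we can then apply it to $w$.
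\end{proof}

\begin{lmm}\label{lem:decomp}
If $\delta$ is small, \eqref{eq:orth} can be solved at $t=0$ with $\|\gamma(0)\|+\bM(0)\lesssim\delta$. If \eqref{eq:orth} holds at a time $t_1<T_*$ at which $\|b\|$ and $\||v|\|_{L^2}$ are small, then $(\gamma,m)$ extends uniquely to a $C^1$ solution of \eqref{eq:orth} near $t_1$.
\end{lmm}
\begin{proof}
The left hand side of \eqref{eq:orth} is
$$P\int\{\eta(t,r+c_0t+\gamma,y)-\eta^b(r)\}\tau_j(r)\,dr,$$
which is a $C^1$-function of $(t,\gamma,m)$ with values in $(PL^2)^2$. Since $\pd_s\eta^b=O(s)$, its differential in $(\gamma,m)$ is $\operatorname{diag}(1,-1)+O(\|b\|+\|\zeta\|_{L^\infty})$. At $t=0$ and $\gamma=m=0$ its value is $O(\delta)$, and $\|\zeta\|_{L^\infty}\lesssim\delta^{2/3}$. Both claims follow from the inverse and implicit function theorems.
\end{proof}

\section{Modulation equations}
Let $\sigma_2(b)=\sigma(b)-c_0-m=O(|b|^2)$, and define
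$$\ell=(\ell_1,\ell_2)=(\gamma_t-m-\sigma_2(b),\,m_t),\qquad \mu(t,y)=\|(b_y,\ell)(t)\|_{C^3(y-1,y+1)}.$$
The function $\mu$ measures how far \eqref{eq:ansatz} is from an exact solution. Since $s_t=\pd_y(\ell_1+\sigma(b))$, we have $|b_t|\lesssim\mu$. Since $b$ and $\gamma_t$ lie in $PL^2$, we have $\|s_t\|+\|(b_y,\ell)\|_{H^4}\lesssim\|b_y\|+\|\ell\|$.

\begin{lmm}\label{lem:mod}
We have $\|\ell\|\lesssim W+\|b_y\|$. Consequently $\|\mu\|\lesssim d$, and $\mu$ and $\gamma_t$ are $o(1)$ in $L^\infty$.
\end{lmm}
\begin{proof}
Conservation of mass reads $\eta_t+\dv_X\int_{-1}^\eta u_h\,dz=0$. Subtracting the same identity for the rotated solitary wave, we obtain
$$\zeta_t+\dv_XF=\ell_1\pd_x\eta^b-\ell_2\pd_m\eta^b-s_t\pd_s\eta^b+O(\rho|b_y|),$$
where $F=\int_{-1}^\eta w_h\,dz+\int_{\bar\eta}^\eta\bar u_h\,dz=O(|v|)$. We substitute this into the time derivative of \eqref{eq:orth}, which is $P\int\{\zeta_t\tau_j-(\sigma(b)+\ell_1)\zeta\tau_j'\}dx=0$. Using
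$$\int\tau_j\dv_XF\,dx=\pd_y\int F_2\tau_j\,dx-\int(F_1-sF_2)\tau_j'\,dx,$$
we find $\|P\ell\|\lesssim W+\|b_y\|+o(1)\|\ell\|$. Finally $\|(I-P)\ell\|=\|(I-P)\sigma_2(b)\|\lesssim\|b_y\|$.
\end{proof}

\section{The energy estimate of $v$}
The functions $\bar\eta$, $\bar u$, $\bar p$ and their derivatives used below are $O(\rho)$. Since rotated solitary waves solve the Euler equations below their own surface, we have
\begin{equation}\label{eq:res}
|\bar u_t+\bar u\cdot\nabla\bar u+\nabla\bar p|+|\dv\bar u|+|\Delta\bar p+\tr(\nabla\bar u)^2|\lesssim\rho(\mu+|\zeta|)\quad\text{in $\Omega(t)$}.
\end{equation}
On $z=\bar\eta$ we have $\bar p=\bar\eta$ and $|\bar\eta_t-\bar u\cdot\bar N|\lesssim\rho\mu$, where $\bar N=(-\nabla_X\bar\eta,1)$. On the bottom $\bar u_3=\bar p_z=0$.

Let $\varpi=z-\bar p$. We define the relative energy and its flux by
$$e=\frac12\int_{-1}^\eta|w|^2dz+\int_{\bar\eta}^\eta\varpi\,dz,\qquad
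\mathbf j=\int_{-1}^\eta\Big(qw_h+\frac12|w|^2u_h\Big)dz+\int_{\bar\eta}^\eta\varpi\bar u_h\,dz.$$
On $z=\bar\eta$ we have $\varpi=0$ and $\varpi_z=\fa+o(1)$, and everywhere $\varpi_z=1+O(\rho)$. Hence $e$ is comparable to $|v|^2$, and $e=\frac12(1+O(\rho))|v|^2$. Let $\mD=|v|^2+\int_{-1}^\eta q^2dz+\mu^2$.

\begin{lmm}\label{lem:rel}
We have $|e_t+\dv_X\mathbf j|\lesssim\rho\mD$.
\end{lmm}
\begin{proof}
By \eqref{eq:res}, $w_t+u\cdot\nabla w+\nabla q$ and $\dv w$ are $O(\rho(|w|+|\zeta|+\mu))$. We multiply the former by $w$ and integrate in $z$. Since $\eta_t=u\cdot N$,
$$\pd_t\int_{-1}^\eta\frac{|w|^2}2dz+\dv_X\int_{-1}^\eta\Big(qw_h+\frac{|w|^2}2u_h\Big)dz=-(q\,w\cdot N)|_{z=\eta}+O(\rho\mD).$$
On $z=\eta$ we have $\varpi=q$ and $\eta_t-\bar u\cdot N=w\cdot N$. Therefore
$$\pd_t\int_{\bar\eta}^\eta\varpi\,dz+\dv_X\int_{\bar\eta}^\eta\varpi\bar u_h\,dz=(q\,w\cdot N)|_{z=\eta}+\int_{\bar\eta}^\eta\{\varpi_t+\dv(\varpi\bar u)\}dz.$$
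The last integrand equals $-\varpi_z(\bar\eta_t-\bar u\cdot\bar N)=O(\rho\mu)$ at $z=\bar\eta$, and its $z$-derivative is $O(\rho)$. Its integral is thus $O(\rho\mD)$. Adding the two identities proves the lemma.
\end{proof}

To show that energy travels more slowly than the solitary wave, we need a bound on the pressure with an almost sharp constant.

\begin{lmm}\label{lem:pressure}
Let $\omega=\sech^2\kappa(r-x_0)$ with $x_0\in\R$. Then, uniformly in $x_0$,
$$\int_{\Omega(t)}\omega q^2\le\Big(1+\frac{\eps^2}8\Big)\int\omega\zeta^2\,dX+C\int\omega\left\{(\rho+o(1))|v|^2+\rho\mu^2\right\}dX.$$
\end{lmm}
\begin{proof}
Let $h=\omega h_0$, where $h_0=\frac12\{(1+\eta)^2-(1+z)^2\}\ge0$. Then $h=0$ on the surface and $h_z=q_z=0$ on the bottom. Green's formula gives
\begin{equation}\label{eq:green}
\int_{\Omega(t)}\left\{-q^2\Delta h+2h|\nabla q|^2+2hq\Delta q\right\}=\int\omega(1+\eta)|N|^2q^2|_{z=\eta}\,dX.
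\end{equation}
The last integrand is $\omega\zeta^2(1+O(\rho)+o(1))$. We have $|\omega'|\le2\kappa\omega$, $|\omega''|\le4\kappa^2\omega$ and $\kappa\le\eps/10$. By \eqref{eq:profile} and Lemma~\ref{lem:interp}, there is a $C_0$ independent of $\eps$ such that
$$-\Delta h\ge(1-3\kappa^2-C_0\eps^4-o(1))\omega\ge(1-\eps^2/20)\omega.$$
Let $F=w\cdot\nabla(u+\bar u)$. Then $|F|\lesssim(\rho+o(1))|w|$, and $F_3=0$ on the bottom. From $\Delta p=-\tr(\nabla u)^2$ and \eqref{eq:res} we get $\Delta q=-\dv F+F_0$, where $|F_0|\lesssim\rho(|w|+|\zeta|+\mu)$. An integration by parts and $h+|\nabla h|\lesssim\omega$ yield
$$\Big|\int2hq\Delta q\Big|\le\int h|\nabla q|^2+\frac{\eps^2}{20}\int\omega q^2+C\int\omega(|F|^2+F_0^2).$$
Inserting these bounds into \eqref{eq:green} gives the result.
\end{proof}

\begin{crl}\label{cor:energy}
We have $\int e^{-2\kappa|r|}\mD\,dX\lesssim d^2$ and $\sup_{t\le T}\||v|\|_{L^2}\lesssim\delta+\bD$.
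\end{crl}
\begin{proof}
The first bound follows from Lemma~\ref{lem:mod} and Lemma~\ref{lem:pressure} with $x_0=0$. The second follows by integrating Lemma~\ref{lem:rel}.
\end{proof}

\section{The virial estimate ahead of the wave}
\begin{lmm}\label{lem:virial}
Let $\chi=1+\tanh\kappa(r-x_0+\nu t)$, where $x_0\in\R$ and $0\le\nu\le\eps^2/4$. Then, uniformly in $x_0$ and $\nu$,
$$\frac d{dt}\int\chi e\,dX+\frac{\eps^2}{10}\int\chi_xe\,dX\le C\int\chi\rho\mD\,dX.$$
\end{lmm}
\begin{proof}
We have $\chi_t=-(c_0-\nu+o(1))\chi_x$, $|\nabla\chi|=(1+o(1))\chi_x$ and $0<\chi_x\le\chi$. Moreover
$$|\mathbf j|\le\frac12\int_{-1}^\eta(q^2+|w|^2)\,dz+C(\rho+o(1))|v|^2.$$
Lemma~\ref{lem:pressure} therefore gives
$$\int\chi_x|\mathbf j|\le\Big(1+\frac{\eps^2}8+o(1)\Big)\int\chi_xe+C\int\chi\rho\mD.$$
Since $c_0-\nu\ge1+\eps^2/4$, the claim follows from Lemma~\ref{lem:rel}.
\end{proof}

\begin{crl}\label{cor:d1}
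We have $\|e^{aL}d_1\|_{L^2(0,T)}\lesssim e^{aL}\delta+e^{-aL}\bD$.
\end{crl}
\begin{proof}
Take $x_0=L$ and $\nu=0$. Then $\chi\rho\le2e^{-2\kappa L}e^{-2\kappa|r|}$, so Corollary~\ref{cor:energy} yields $\|d_1\|_{L^2(0,T)}\lesssim\delta+e^{-\kappa L}\bD$. It remains to recall that $\kappa=2a$.
\end{proof}

We call a function of time \emph{negligible} if its $L^2(0,T)$-norm is bounded by an expression of the form
\begin{equation}\label{eq:negl}
\bE=C_L\delta+(Ce^{-aL}+o(1))\bD.
\end{equation}
Functions of $y$ are measured here in $L^2(\R)$, and pairs $(\zeta,\varphi)$ in $X_a$. We write $\approx$ for equality up to a negligible term. Thus $e^{aL}d_1$, $e^{-aL}d$ and $o(1)d$ are negligible. If $f$ is smooth and $f(b)=O(|b|^2)$, then $\|\pd_yf(b)\|=o(1)d$. Hence, for every smooth symbol $M$,
\begin{equation}\label{eq:quad}
(I-P)f(b)\approx0,\qquad M(D)Pf(b)\approx M(0)Pf(b).
\end{equation}
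Note that $f(b)$ itself need not be negligible.

\section{The weighted estimate of $v_2$}
Let $\Phi=\phi-\bar\phi$. Then
\begin{equation}\label{eq:gradPhi}
\nabla\Phi=w-(0,\,b_y\cdot\pd_b\phi^b,\,0),\qquad|\pd_b\phi^b|\lesssim\min(1,e^{-4\kappa r}).
\end{equation}
We pull $\zeta$ and $\Phi$ back by the diffeomorphism
$$\Psi_t:\Omega_0\to\Omega(t),\qquad\Psi_t(x,y,z)=\Big(x+c_0t+\gamma,\ y,\ -1+(1+z)\frac{1+\eta(t,x+c_0t+\gamma,y)}{1+\eta_0(x)}\Big),$$
without changing their names. Thus $x$ now stands for $r$. Let $\varphi$ be the trace of $\Phi$ on the surface.

We now cut off the part of the perturbation ahead of $x=L$. The energy controls only $\nabla\Phi$, so we first subtract an average. Fix a smooth function $\theta_0$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set $\theta=\theta_0(x-L)$ and
$$\Phi_*(t,y)=-P\int\theta'\varphi\,dx,\qquad\Phi_2=\theta(\Phi-\Phi_*),\qquad v_2=\theta(\zeta,\varphi-\Phi_*).$$
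Adding back the linear part of the modulation, we define
$$\tilde\Phi=\Phi_2-\gamma\pd_x\phi_0+m\pd_c\phi_0,\qquad\tv=v_2-\gamma\xi^1+m\xi^2.$$

\begin{lmm}\label{lem:eq}
The functions $\|\Delta\tilde\Phi\|_{L^2_a}$ and $e^{aL}\|\pd_y\Phi_*\|$ are negligible. Moreover $\|\tv(0)\|_{X_a}\le C_L\delta$ and
\begin{equation}\label{eq:tv}
\pd_t\tv\approx\mL\tv-\sigma_2(b)\xi^1.
\end{equation}
\end{lmm}
\begin{proof}
\emph{Step 1: the equations.} Before the change of variables we have $\Delta\Phi=-\Delta\bar\phi$ and, on $z=\eta$,
\begin{align*}
\zeta_t+\nabla_X\bar\phi\cdot\nabla_X\zeta-\nabla\Phi\cdot N&=\nabla\bar\phi\cdot\bar N-\bar\eta_t,\\
\Phi_t+\nabla\bar\phi\cdot\nabla\Phi+\tfrac12|\nabla\Phi|^2&=-(\bar\phi_t+\tfrac12|\nabla\bar\phi|^2+z).
\end{align*}
The three right hand sides vanish when $\mu=\zeta=0$, whatever the value of $b$. Their linear parts, with coefficients frozen at $b=0$, are
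$$s_y\pd_x\phi_0-m_{yy}\pd_c\phi_0,\qquad-V'\zeta+\ell_1\eta_0'-\ell_2\pd_c\eta_0,\qquad-\fa\zeta+\ell_1V-\ell_2\pd_c\phi_0.$$
Here the extension of $\phi_c$ contributes only $O(\zeta^2)$ to $\Delta\bar\phi$.

Let $\mu_j$ and $B_j$ be the suprema of $\mu$ and of $|b|+\mu$ on $Q_j$. Over $Q_j$, the functions $\nabla\Psi_t-I$ and $\pd_t\Psi_t-(c_0,0,0)$ are $O(A_j+B_j)$ in $C^1$. For the latter we express $\zeta_t$ by its equation. By the chain rule, Taylor's formula and $\pd_z\phi_0|_{z=\eta_0}=-\fc\eta_0'$, we obtain
\begin{equation}\label{eq:sys}
\begin{gathered}
\Delta\Phi=s_y\pd_x\phi_0-m_{yy}\pd_c\phi_0+f_0\ \text{ in }\Omega_0,\qquad\Phi_z|_{z=-1}=0,\\
\pd_t(\zeta,\varphi)=\big((\fc\zeta)_x+\pd_N\Phi,\ \fc\varphi_x-\fa\zeta\big)+\ell_1\xi^1-\ell_2\xi^2+(f_1,f_2),
\end{gathered}
\end{equation}
where $f=(f_0,f_1,f_2,\nabla f_2)$ satisfies $|f|\lesssim(A_j+B_j)(A_j+\mu_j)$ over $Q_j$.

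\emph{Step 2: the nonlinear terms.} Let $\sum'$ denote summation over $j_1\le L$, $j_2\in\mathbb Z$, with the weight $e^{2aj_1}$. Then $\sum'(E_j+\mu_j^2)\le C_Ld^2$. Since $\|b\|_{L^6}^6\le\|b\|^4\|b_y\|^2$, we also have $\sum'B_j^6=o(1)d^2$. By Lemma~\ref{lem:interp}, $A_j^4=o(1)E_j$. H\"older's inequality gives
$$\sum{}'B_j^2A_j^2\lesssim\Big(\sum{}'B_j^6\Big)^{1/3}\Big(\sum{}'E_j\Big)^{2/3}=o(1)d^2.$$
Hence $\|f\|_{L^2_a(x<L+1)}=o(1)d$.

\emph{Step 3: the cutoff.} Let $\Omega_L=\Omega_0\cap\{L<x<L+1\}$ and $d_*=d_1+e^{-4\kappa L}d$, so that $e^{aL}d_*$ is negligible. By \eqref{eq:gradPhi}, $\|\nabla\Phi\|_{L^2(\Omega_L)}\lesssim d_*$. We bound $(I-P)\Phi$ by $\pd_y\Phi$. We bound $P\Phi-\Phi_*$ by the Poincar\'e and trace inequalities on the sections of $\Omega_L$. Since $\Phi_*=P\Phi_*$, this gives
\begin{equation}\label{eq:slab}
\|\Phi-\Phi_*\|_{H^1(\Omega_L)}+\|\pd_y\Phi_*\|_{H^1}\lesssim d_*.
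\end{equation}
The equation for $\varphi$ and an integration by parts in $x$ then give $\|\pd_t\Phi_*\|_{H^1}\lesssim d_*+o(1)d$.

The pair $(\theta\zeta,\Phi_2)$ solves \eqref{eq:sys} with $f_0,f_1,f_2$ replaced by
\begin{gather*}
\theta f_0+2\theta'\Phi_x+\theta''(\Phi-\Phi_*)-\theta\pd_y^2\Phi_*,\\
\theta f_1-\theta'\fc\zeta+\theta'\eta_0'(\varphi-\Phi_*),\qquad
\theta f_2-\theta'\fc(\varphi-\Phi_*)-\theta\pd_t\Phi_*,
\end{gather*}
up to $1-\theta$ times the terms containing $s_y$, $m_{yy}$ and $\ell$. In $L^2_a$, $L^2_a$ and $H^{1/2}_a$ respectively, all these errors are $O(e^{aL}d_*)+o(1)d$. Hence $\Delta\tilde\Phi$ is negligible in $L^2_a$. By \eqref{eq:ell}, we may replace $\pd_N\tilde\Phi$ by $G$ applied to the trace of $\tilde\Phi$. Now \eqref{eq:tv} follows from $\mL(0)\xi^1=0$, $\mL(0)\xi^2=-\xi^1$ and the definition of $\ell$.

Finally, the bound on $\tv(0)$ follows from Lemma~\ref{lem:decomp}, \eqref{eq:gradPhi}, \eqref{eq:slab} and the weighted Poincar\'e inequality $\|\Phi_2\|_{L^2_a}\lesssim\|\nabla\Phi_2\|_{L^2_a}$.
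\end{proof}

\begin{lmm}\label{lem:v2}
Let $n=P\mH(\tv)$. Then
\begin{equation}\label{eq:slave}
\tv\approx g_1(D)\gamma+g_2(D)n,\qquad\bD\lesssim\|(s_y,n_y)\|_{L^2((0,T)\times\R)}+\bE.
\end{equation}
\end{lmm}
\begin{proof}
By \eqref{eq:quad} and $\Pi(0)\xi^1=\xi^1$, we have $(I-\bP)(\sigma_2(b)\xi^1)\approx0$. Duhamel's formula for \eqref{eq:tv}, Corollary~\ref{cor:lin}(1) and Young's inequality then give $(I-\bP)\tv\approx0$. By \eqref{eq:orth},
\begin{equation}\label{eq:coord}
P\la\tv,\tau_1\ra=-\gamma,\qquad P\la\tv,\tau_2\ra=m.
\end{equation}
The first claim now follows from Corollary~\ref{cor:lin}(2).

Recall that $g_j(k)=g_j(0)+O(k^2)$ and $\gamma_{yy}=s_y$. Hence $\tv+\gamma\xi^1-n\xi^2/E'$ is $O(\|(s_y,n_y)\|)$ up to a negligible term. By \eqref{eq:coord} the same holds for $m-n/E'$, and therefore for $v_2$ and $m_y$. On the other hand, \eqref{eq:gradPhi} and \eqref{eq:ell} give
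$$d_2\lesssim\|v_2\|_{X_a}+\|b_y\|+\|\Delta\tilde\Phi\|_{L^2_a}+e^{aL}\|\pd_y\Phi_*\|.$$
Together with Corollary~\ref{cor:d1}, this proves the second claim.
\end{proof}

\section{The conservation laws on the crest}
Let $e^\circ=\frac12\eta^2+\frac12\int_{-1}^\eta|u|^2dz$ and $\mathbf j^\circ=\int_{-1}^\eta(p+\frac12|u|^2)u_h\,dz$ be the physical energy density and flux, so that $e^\circ_t+\dv_X\mathbf j^\circ=0$. We attribute to the crest whatever is not relative energy:
$$\mM(t,y)=\int(e^\circ-e)\,dx,\qquad\mJ(t,y)=\int(\mathbf j^\circ_2-\mathbf j_2)\,dx.$$
By Lemma~\ref{lem:rel} and Corollary~\ref{cor:energy},
\begin{equation}\label{eq:cons}
\|\mM_t+\mJ_y\|_{L^1(\R)}\lesssim d^2.
\end{equation}
Let $U=(s,P(\mM-E(c_0)))$ and $\beta=(\beta_+,\beta_-)=S(D)U$. Both are real valued.

\begin{lmm}\label{lem:beta}
We have $\|\beta\|\lesssim\|b\|+W$, $\|b\|\lesssim\|\beta\|+W$, $\|\beta_y\|\lesssim d$ and $(s_y,n_y)\approx U_y$. There are fixed real quadratic forms $\mathcal Q_\pm$ such that
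\begin{equation}\label{eq:beta}
\pd_t\beta_\pm=\lambda(\pm D)\beta_\pm+\pd_yP\big(\mathcal Q_\pm(\beta)+F_\pm\big)+R_\pm,\qquad F_\pm\approx0,\quad\|R_\pm\|\lesssim d^2.
\end{equation}
\end{lmm}
\begin{proof}
Since $\bar p+\frac12|\bar u|^2=\sigma\phi^b_x$, we have
\begin{align*}
e^\circ-e&=\tfrac12\bar\eta^2+\bar\eta\zeta+\int_{-1}^\eta\big(\tfrac12|\bar u|^2+\bar u\cdot w\big)dz+O(\rho\zeta^2),\\
\mathbf j^\circ_2-\mathbf j_2&=\int_{-1}^\eta\big\{(\sigma\phi^b_x+\bar u\cdot w)(\bar u_2+w_2)+q\bar u_2\big\}dz+O(\rho\zeta^2).
\end{align*}
We integrate in $x$, pull back by $\Psi_t$, and use $\bar u_2=-s\phi_x^b$ and Corollary~\ref{cor:energy}. Up to errors of size $o(1)d$ in $L^2(\R)$, this gives
\begin{align*}
\mM-E(c_0)&=E'm+H_2(b)+c_0\int V\zeta+\iint_\Sigma\nabla\phi_0\cdot w,\\
\mJ&=J_2(b)+c_0\iint_\Sigma(w_2-s\pd_x\phi_0)\pd_x\phi_0,
\end{align*}
where $H_2$ and $J_2$ are smooth and $O(|b|^2)$. The error in the first line is in fact $o(1)W$, so
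\begin{equation}\label{eq:U}
\|U-(s,E'm+PH_2(b))\|\lesssim W.
\end{equation}
This proves the three inequalities of the lemma.

By \eqref{eq:gradPhi}, on $x<L$ the field $w$ equals $\nabla\Phi_2+(0,m_y\pd_c\phi_0+\pd_y\Phi_*,0)$, up to $o(1)(|w|+|b_y|)$. The contributions of $x>L$ and of $\pd_y\Phi_*$ to the integrals above are negligible by \eqref{eq:slab}. Comparing with \eqref{eq:HK}, we find
\begin{equation}\label{eq:MJ}
U\approx(s,n+PH_2(b)),\qquad\mJ\approx\pd_y\mK(\tilde\Phi)+J_2(b).
\end{equation}
In particular $(s_y,n_y)\approx U_y$.

We now compute the fluxes. By \eqref{eq:coord}, $\gamma_t=-P\la\pd_t\tv,\tau_1\ra$. The map $v\mapsto P\la\mL v,\tau_1\ra$ is bounded from $X_a$ to $L^2(\R)$, because $\tau_1$ is smooth. By Lemma~\ref{lem:eq} and \eqref{eq:ell}, we may replace $\tilde\Phi$ in \eqref{eq:MJ} by the harmonic extension of its trace. We can therefore insert \eqref{eq:slave} into \eqref{eq:tv} and \eqref{eq:MJ}. By \eqref{eq:lincons}, the value of $\mK$ on the potential of $g_j(k)$ is $\alpha_{2j}/k^2$. Thus
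$$(\gamma_t,-P\mJ)\approx A(D)(s,n)+P(\sigma_2(b),-J_2(b))\approx A(D)U+Pf(b),$$
where $f=(\sigma_2,-J_2)-A(0)(0,H_2)$. In the last step we used \eqref{eq:quad}. Since
$$U_t=\pd_y(\gamma_t,-P\mJ)+(0,P(\mM_t+\mJ_y)),$$
applying $S(D)$ and using \eqref{eq:cons} gives \eqref{eq:beta} with $S(0)f(b)$ in place of $\mathcal Q(\beta)$.

Let $M_0=\operatorname{diag}(1,1/E')S(0)^{-1}$, and let $\mathcal Q$ be the quadratic Taylor polynomial of $S(0)f(M_0\,\cdot)$. By \eqref{eq:U}, $\|b-M_0\beta\|\lesssim d+\|b\|_{L^\infty}\|b\|$. Moreover
\begin{equation}\label{eq:agmon}
\|b\|_{L^\infty}^2+\|\beta\|_{L^\infty}^2\le\|b\|\|b_y\|+\|\beta\|\|\beta_y\|=o(1)d.
\end{equation}
It follows that
$$\|S(0)f(b)-\mathcal Q(\beta)\|\lesssim(\|b\|_{L^\infty}+\|\beta\|_{L^\infty})(d+\|b\|_{L^\infty}\|b\|)=o(1)d.\qedhere$$
\end{proof}

\begin{lmm}\label{lem:crest}
We have $\sup_{t\le T}\|\beta\|+\|\beta_y\|_{L^2((0,T)\times\R)}\lesssim\bE$.
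\end{lmm}
\begin{proof}
Let $I_\pm=\int\beta_\pm^2\pd_y\beta_\mp\,dy$. After integration by parts, $\int\beta_y\cdot\mathcal Q(\beta)\,dy$ is a linear combination of $I_+$ and $I_-$. Hence \eqref{eq:beta} gives, for some constants $C_\pm$,
$$\frac12\frac d{dt}\|\beta\|^2+\nu_0\|\beta_y\|^2\le C_+I_++C_-I_-+\|\beta_y\|\|F\|+o(1)d^2.$$
We remove $I_\pm$ by using that $\beta_+$ and $\beta_-$ travel in opposite directions. By Proposition~\ref{prop:sign},
$$\pd_t\beta_\pm=\pm\lambda_1\pd_y\beta_\pm+\pd_yZ_\pm+R_\pm,\qquad\|Z\|\lesssim\|\beta_y\|+\|F\|+\|\beta\|_{L^\infty}\|\beta\|.$$
Therefore, by \eqref{eq:agmon},
$$\Big|\frac d{dt}\int\beta_\pm^2\beta_\mp\,dy\pm2\lambda_1I_\pm\Big|\lesssim\|\beta\|_{L^\infty}\|\beta_y\|\|Z\|+o(1)d^2=o(1)(d^2+\|F\|^2).$$
We combine the two inequalities and integrate in time. The lemma follows because $|\int\beta_\pm^2\beta_\mp|=o(1)\|\beta\|^2$ and $\|\beta(0)\|\lesssim\delta$.
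\end{proof}

\section{Proof of Theorems~\ref{thm:1} and \ref{thm:2}}\label{sec:thms}
\begin{proof}[Proof of Theorem~\ref{thm:1}]
By Lemmas~\ref{lem:v2}, \ref{lem:beta} and \ref{lem:crest},
$$\bD\le C_L\delta+(Ce^{-aL}+o(1))\bD.$$
Fix $L$ so that $Ce^{-aL}\le1/4$. Then fix $\delta_1>0$ so that, whenever $\bM(T)\le\delta_1$, all the preceding estimates hold and the last $o(1)$ is at most $1/4$. Since $\bD(T)$ is finite, we get $\bD(T)\le C_L\delta$. Corollary~\ref{cor:energy} and Lemmas~\ref{lem:beta} and \ref{lem:crest} now give
\begin{equation}\label{eq:final}
\bM(T)+\bD(T)\le C_*\delta,
\end{equation}
where $C_*$ is independent of $T$.

Take $\delta_0$ so small that $C_*\delta_0<\delta_1/2$ and that Lemma~\ref{lem:decomp} starts the decomposition with $\bM(0)<\delta_1/2$. Let $[0,T_1)$ be the largest interval on which the decomposition exists with $\bM<\delta_1$. By Lemma~\ref{lem:mod}, $(\gamma_t,m_t)$ is bounded in $L^2(\R)$ on this interval. If $T_1<T_*$, then $(\gamma,m)$ has a limit at $T_1$, and \eqref{eq:final} and Lemma~\ref{lem:decomp} extend it beyond $T_1$. Hence $T_1=T_*$. Now \eqref{eq:os} and \eqref{eq:os2} follow from \eqref{eq:final} and Lemmas~\ref{lem:interp} and \ref{lem:mod}.
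\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
By \eqref{eq:final}, $d\in L^2(0,\infty)$. Lemma~\ref{lem:virial} with $\nu=\eps^2/4$ gives
$$\int\chi e\,dX\Big|_t\le\int\chi e\,dX\Big|_{t_1}+C\int_{t_1}^\infty d^2\,dt'\qquad(t\ge t_1).$$
The right hand side is as small as we please if we choose first $t_1$ and then $x_0$ large. We have $|\gamma|\le C\delta(1+t)$, and we may assume $C\delta_0<\eps^2/40$. Thus $\chi\ge1$ on $x\ge c_1t-3$ for large $t$. This proves \eqref{eq:as}. It also shows that $W\to0$ and, by Lemma~\ref{lem:interp}, that $\zeta\to0$ uniformly on $x\ge c_1t$.

The function $\|b_y\|^2$ is integrable, and its derivative is bounded by Lemma~\ref{lem:mod}. So it tends to $0$. Hence $\|b\|_{L^\infty}\to0$, and Lemma~\ref{lem:mod} gives $\|\ell\|_{L^\infty}\to0$. This proves \eqref{eq:as2}.
\end{proof}

\section{Appendix: Damping of the resonant modes}\label{sec:app}
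We prove Proposition~\ref{prop:sign} by comparison with the linearized KP-II operator on $L^2_{\hat a}(\R)$,
$$\mathcal B(K)f=\tfrac12\big(f-\tfrac13f''-3\Theta f\big)'+\tfrac K2\pd^{-1}f.$$
We use the following known facts. Zero is an isolated eigenvalue of $\mathcal B(0)$ of algebraic multiplicity two (\cite{PW}). For $K>0$, $\mathcal B(K)$ has no eigenvalue in the closed right half plane. For small $K>0$ its eigenvalues near $0$ are
$$\Lambda_\pm(K)=\pm i\sqrt{K/3}\,\big(1\pm\tfrac43i\sqrt K\big)^{1/2}.$$
The last two facts are in \cite[Sections 2 and 3]{M2}, up to scaling. In this section all constants are independent of $\eps$.

\begin{lmm}\label{lem:limit}
There is a $\nu_1>0$ with the following property. Let $\eps\to0$ along a sequence, and let $\lambda=\eps^3\Lambda$ be an approximate eigenvalue of $\mL(k)$. Suppose that $k^2=\eps^4K$, $\Re\Lambda\ge-\nu_1$ and $\operatorname{dist}(K,[0,\hat k_0^2])\le\nu_1$. Then a subsequence of $(\Lambda,K)$ has a finite limit $(\Lambda_*,K_*)$, and $\Lambda_*$ is an eigenvalue of $\mathcal B(K_*)$.
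\end{lmm}
\begin{proof}
Let $(\zeta,\varphi)$ be an approximate eigenvector. For each $\eps$ its defect can be made as small as we like, so we omit it from the formulas. Let $\Phi=\Phi_k[\varphi]$, $w=(w_1,w_3)=\nabla_{x,z}\Phi$, $u_0=\nabla\phi_0$ and $q=-\lambda\Phi+c_0w_1-u_0\cdot w$. Then in $\Sigma$,
\begin{gather*}
\lambda w-c_0w_x+u_0\cdot\nabla w+w\cdot\nabla u_0+\nabla q=0,\\
\dv w=k^2\Phi,\qquad\Delta q=k^2q-2\dv(w\cdot\nabla u_0).
\end{gather*}
On the surface, $q=\fa\zeta$ and $\pd_N\Phi=\lambda\zeta-(\fc\zeta)_x$.

In this proof, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to the measure $\eps e^{2ax}dx$ or $\eps e^{2ax}dxdz$. Normalize $\|\zeta\|^2+\|w\|^2=1$. Let $\varrho=\sech ax$ and $Y=\|\sqrt\varrho\,\zeta\|^2+\|\sqrt\varrho\,w\|^2$. The weighted Poincar\'e inequality gives $\|\Phi\|+\|\varphi\|\lesssim\eps^{-1}$. Pairing the first equation with $w$ and using \eqref{eq:profile}, we get
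$$ac_0\le2a\Re(q,w_1)+\Re(q,k^2\Phi)+C\eps^3(\nu_1+Y).$$
Since $\Re(w_1,\Phi)=-a\|\Phi\|^2+O(\eps)$, we have $\Re(q,k^2\Phi)\le C\eps^3(\nu_1+\eps^2+\|q-w_1\|)$. Formula \eqref{eq:green} on $\Sigma$ with $\omega=e^{2ax}$ gives, as in Lemma~\ref{lem:pressure},
$$\|q\|^2+\|\sqrt{h_0}\nabla q\|^2\le(1+\eps^2/8)\|\zeta\|^2+C\eps^2Y.$$
We now use $2\Re(q,w_1)=\|q\|^2+\|w_1\|^2-\|q-w_1\|^2$ and $c_0\ge1+\eps^2/2$. For small $\nu_1$ we obtain
\begin{equation}\label{eq:coer}
\eps^2+\|q-w_1\|^2+\|w_3\|^2+\|\sqrt{h_0}\nabla q\|^2\lesssim\eps^2Y.
\end{equation}

Let $q_0(x)$ be the mean of $q$ over $-1<z<-1/2$. By \eqref{eq:coer} and Hardy's inequality in $z$, $\|q-q_0\|+\|w_1-q_0\|\lesssim\eps$. As a function of $\hat x=\eps x$, $q_0$ is bounded in $H^1_{\hat a}$. A subsequence converges to some $f$ weakly in $H^1_{\hat a}$, and strongly for the norm $\|\sqrt\varrho\,\cdot\|$. If $f=0$, then $\sqrt\varrho\,q$ and $\sqrt\varrho\,w$ tend to $0$. By \eqref{eq:green} with $\omega=\varrho e^{2ax}$, so does $\sqrt\varrho\,\zeta$. This contradicts $Y\gtrsim1$, and hence $f\ne0$.

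All limits below are taken in the sense of distributions in $\hat x$. We have $\eps\Phi\to\pd^{-1}f\neq0$ and $\varphi_x\to f$, while $\|\lambda\Phi\|\lesssim\eps$ by \eqref{eq:coer}. Thus $|\lambda|\lesssim\eps^2$, and $\fa\zeta=\fc\varphi_x-\lambda\varphi\to f$. Let $M=\int_{-1}^{\eta_0}w_1dz$ and $M_1=\int_{-1}^{\eta_0}(1+z)w_3dz$. Integration by parts in $z$ gives
$$(1+\eta_0)\varphi_x=M+\pd_xM_1,\qquad M_1=-\pd_x\int h_0w_1dz+(1+\eta_0)\eta_0'M+k^2\int h_0\Phi\,dz.$$
Since $\int h_0\,dz\to1/3$, it follows that $\eps^{-2}(\varphi_x-M)\to-\Theta f-\frac13f''$. The eigenvalue equation implies
$$\lambda(\zeta+\varphi_x)=\pd_x\{(\fc-1)(\zeta+\varphi_x)+(1-\fa)\zeta+\varphi_x-M\}+k^2\int\Phi\,dz.$$
We divide by $\eps^3$ and pass to a subsequence along which $K\to K_*$. Since $\eps^{-2}(\fc-1)\to\frac12-\Theta$, the right hand side tends to $2\mathcal B(K_*)f$. Since $\zeta+\varphi_x\to2f\ne0$, $\Lambda$ has a finite limit $\Lambda_*$, and $\mathcal B(K_*)f=\Lambda_*f$.
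\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sign}]
Choose $r_0<\min(\nu_1,\hat a/6)$ and then $r_1<\nu_1$ so small that, for $|K|\le r_1$, $\mathcal B(K)$ has two eigenvalues in $|\Lambda|<r_0$ and no other spectrum in $|\Lambda|\le r_0$. By Lemma~\ref{lem:limit}, for small $\eps$ and $|K|\le r_1$ the circle $|\Lambda|=r_0$ contains no approximate eigenvalue of $\eps^{-3}\mL(k)$. It lies in the resolvent set for $K=0$, and hence for $|K|\le r_1$ by the method of continuity. So it encloses exactly two eigenvalues. Their sum and product are analytic in $K$, bounded uniformly in $\eps$, and zero at $K=0$.

For fixed small $K>0$ the spectrum is symmetric under conjugation. Lemma~\ref{lem:limit} therefore shows that the two eigenvalues tend to $\Lambda_+(K)$ and $\Lambda_-(K)$. By Vitali's theorem, their sum and product, divided by $K$, converge uniformly near $K=0$ to $-4/(3\sqrt3)+O(K)$ and $1/3+O(K)$. Hence there is a $K_1>0$, independent of $\eps$, such that for $0<K\le K_1$ the two eigenvalues are complex conjugates with negative real part. By continuity they are $\eps^{-3}\lambda(\pm k)$, and the stated expansion follows. For $K_1\le K\le\hat k_0^2$, Lemma~\ref{lem:limit} excludes eigenvalues with $\Re\lambda\ge0$ when $\eps$ is small.
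\end{proof}

\begin{thebibliography}{99}
\bibitem{APS} J.~C. Alexander, R.~L. Pego and R.~L. Sachs, \emph{On the transverse instability of solitary waves in the Kadomtsev--Petviashvili equation}, Phys. Lett. A 226 (1997).
\bibitem{BCM} J. Bae, S. Cuccagna and M. Maeda, \emph{Conditional asymptotic stability of solitary waves of the Euler--Poisson system on the line}, arXiv:2603.05334.
\bibitem{Be} J.~T. Beale, \emph{The existence of solitary water waves}, Comm. Pure Appl. Math. 30 (1977).
\bibitem{Da} C.~M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Ration. Mech. Anal. 70 (1979).
\bibitem{FH} K.~O. Friedrichs and D.~H. Hyers, \emph{The existence of solitary waves}, Comm. Pure Appl. Math. 7 (1954).
\bibitem{KP} B.~B. Kadomtsev and V.~I. Petviashvili, \emph{On the stability of solitary waves in weakly dispersing media}, Sov. Phys. Dokl. 15 (1970).
\bibitem{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the subcritical gKdV equations revisited}, Nonlinearity 18 (2005).
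\bibitem{Mi} A. Mielke, \emph{On the energetic stability of solitary water waves}, Phil. Trans. R. Soc. Lond. A 360 (2002).
\bibitem{M1} T. Mizumachi, \emph{Asymptotic stability of lattice solitons in the energy space}, Comm. Math. Phys. 288 (2009).
\bibitem{M2} T. Mizumachi, \emph{Stability of line solitons for the KP-II equation in $\R^2$}, Mem. Amer. Math. Soc. 238 (2015).
\bibitem{M3} T. Mizumachi, \emph{Stability of line solitons for the KP-II equation in $\R^2$. II}, Proc. Roy. Soc. Edinburgh Sect. A 148 (2018).
\bibitem{MPQ} T. Mizumachi, R.~L. Pego and J.~R. Quintero, \emph{Asymptotic stability of solitary waves in the Benney--Luke model of water waves}, Differential Integral Equations 26 (2013).
\bibitem{MS} T. Mizumachi and Y. Shimabukuro, \emph{Stability of Benney--Luke line solitary waves in 2 dimensions}, SIAM J. Math. Anal. 52 (2020).
\bibitem{MT0} T. Mizumachi and N. Tzvetkov, \emph{Stability of the line soliton of the KP-II equation under periodic transverse perturbations}, Math. Ann. 352 (2012).
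\bibitem{MT} T. Mizumachi and N. Tzvetkov, \emph{$L^2$-stability of solitary waves for the KdV equation via Pego and Weinstein's method}, arXiv preprint (2014).
\bibitem{PS} R.~L. Pego and S.-M. Sun, \emph{Asymptotic linear stability of solitary water waves}, Arch. Ration. Mech. Anal. 222 (2016); arXiv:1009.0494.
\bibitem{PW} R.~L. Pego and M.~I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. 164 (1994).
\bibitem{RS} F. Rousset and C. Sun, \emph{Transverse linear stability of one-dimensional solitary gravity water waves}, arXiv:2402.11115.
\bibitem{RS2} F. Rousset and C. Sun, \emph{Transverse asymptotic stability of line solitary waves for the ionic Euler--Poisson system}, arXiv:2507.23572.
\bibitem{RT} F. Rousset and N. Tzvetkov, \emph{Transverse instability of the line solitary water-waves}, Invent. Math. 184 (2011).
\bibitem{Wh} G.~B. Whitham, \emph{Linear and Nonlinear Waves}, Wiley, 1974.
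\end{thebibliography}
\end{document}
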